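\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Cr}{\operatorname{Cr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
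\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Noncommutative $L_p$ spaces of Cremona groups]{Approximation properties of noncommutative $L_p$ spaces of Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 46L52, 46L07, Secondary 14E07, 43A22, 14G40}
\keywords{Noncommutative $L_p$ space, Fourier multiplier, completely bounded approximation property, Cremona group, Hodge index theorem}

\begin{abstract}
We determine the critical exponent for summing Fourier series on the Cremona groups $\Cr_2(\Q)$ and $\Cr_3(\F_q)$. Their noncommutative $L_p$ spaces have the completely contractive approximation property for $4/3<p<4$, and this range is optimal up to its endpoints. The positive result holds for every group of birational transformations of a surface over a global field or of a threefold over a finite field. As an application, we distinguish the von Neumann algebras of several Cremona groups. The main estimate, which follows from the Hodge index theorem, bounds the complex powers of the degree as Fourier multipliers on $L_4$.
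\end{abstract}

\maketitle

\section{Introduction and main results}

Let $G$ be a discrete group, $\lambda$ its left regular representation and $\LL G$ its von Neumann algebra. Every element $a$ of the noncommutative space $L_p(\LL G)$ has a Fourier series $\sum_ga_g\lambda(g)$. A summation method for such series is a net of finitely supported functions $\varphi_j$ on $G$ such that $\sum_g\varphi_j(g)a_g\lambda(g)$ converges to $a$. If these Fourier multipliers are uniformly bounded with matrix coefficients, then $L_p(\LL G)$ has the completely bounded approximation property (CBAP). If the bound is one, it has the completely contractive approximation property (CCAP). Both properties depend only on the algebra $\LL G$, which is one reason for the interest in the following question.

\begin{problem}
Given $G$, for which $1<p<\infty$ does $L_p(\LL G)$ have the CBAP?
\end{problem}

M. Junge and Z.-J. Ruan \cite{JR03} showed that every $p$ is allowed if $G$ is weakly amenable, and also if $G$ is hyperlinear and has the approximation property of Haagerup and Kraus. The first obstruction was found by V. Lafforgue and M. de la Salle \cite{LdlS11}: for $\SL_3(\Z)$ the CBAP fails when $p>4$ or $p<4/3$. T. de Laat and M. de la Salle \cite{dLdlS18} obtained larger ranges of failure in higher rank, and M. de la Salle \cite{dlS26} related the remaining exponents to the Kakeya conjecture. Recently X. Lai and S. Liu \cite{LL26} proved the CCAP for $4/3\le p\le4$ for all discrete subgroups of $\SL_3$ over a local field.

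In this paper we study the problem for groups of birational transformations. Write $\Bir(X)$ for the group of birational self-maps of a variety $X$ over a field $k$, and $\Cr_n(k)=\Bir(\PP^n_k)$ for the Cremona group. Thus $\Cr_2(\Q)$ is the automorphism group of the field $\Q(x,y)$. The groups $\Cr_2(\Q)$ and $\Cr_3(\F_q)$ contain $\SL_3(\Z)$, so the results of \cite{JR03} do not apply to them, and they are not covered by \cite{LL26} either. To our knowledge, the CBAP was not known for either group at any exponent $p\neq2$. Our main result is as follows.

\begin{theorem}\label{t:main}
Let $X$ be a variety over a field $k$ and let $G$ be a subgroup of $\Bir(X)$.
\begin{enumerate}[\rm(i)]
\item Suppose that $k$ is finite and $\dim X=3$, or that $k$ is a global field and $\dim X=2$. Then $L_p(\LL G)$ has the CCAP for $4/3<p<4$.
\item Suppose that $k$ is finite and $\dim X=2$. Then $L_p(\LL G)$ has the CCAP for $1<p<\infty$.
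\item If $G=\Cr_3(k)$ with $k$ finite, or $G=\Cr_2(k)$ with $k$ global, then $L_p(\LL G)$ fails the CBAP for $1<p<4/3$ and for $4<p<\infty$.
\end{enumerate}
In {\rm(i)} and {\rm(ii)} the approximating maps are finitely supported Fourier multipliers.
\end{theorem}

Part (i) is the substance of the theorem, while (iii) follows directly from \cite{LdlS11}. Part (i) applies for instance to the group of polynomial automorphisms of affine $3$-space over a finite field, and to its Kazhdan subgroups constructed in \cite{CK23}. We obtain the following consequence for von Neumann algebras.

\begin{corollary}\label{c:main}
Let $k,k'$ be finite fields and let $K,K'$ be global fields.
\begin{enumerate}[\rm(i)]
\item For $n\ge3$, neither $\LL\Cr_n(k')$ nor $\LL\Cr_{n-1}(K')$ embeds in $\LL\Cr_2(k)$.
\item For $n\ge5$, neither $\LL\Cr_n(k')$ nor $\LL\Cr_{n-1}(K')$ embeds in $\LL\Cr_3(k)$ or in $\LL\Cr_2(K)$.
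\end{enumerate}
In particular $\LL\Cr_2(\F_q)$, $\LL\Cr_2(\Q)$ and $\LL\Cr_4(\Q)$ are pairwise non-isomorphic.
\end{corollary}

We do not decide the endpoints $p=4/3,4$ in Theorem \ref{t:main}(i), nor the case $n=4$ in Corollary \ref{c:main}(ii).

Our summation method is built from the degree. Let $H$ be a very ample line bundle on a variety $X$ of dimension $n$, and put
\[
\deg(g)=(H^{n-1}\cdot g^*H)/(H^n),\qquad g\in\Bir(X).
\]
For $X=\PP^n$ and $H=\mathcal O(1)$, this is the degree of the coprime homogeneous polynomials that define $g$. The main estimate holds over an arbitrary field.

\begin{theorem}\label{t:deg}
Let $X$ be a variety of dimension three and $G=\Bir(X)$. For $\Re z>0$, the Fourier multiplier with symbol $\deg^{-z}$ has completely bounded norm at most $\Gamma(\Re z)/|\Gamma(z)|$ on $L_4(\LL G)$. In particular $\deg^{-t}$ is completely contractive on $L_4(\LL G)$ for every $t>0$.
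\end{theorem}

Let us describe the proof. For a surface, the Hodge index theorem gives an action of $\Bir(X)$ on an infinite-dimensional hyperbolic space (see \cite{Can11}), and the functions $\deg^{-t}$ are positive definite. In dimension three this is false in general, because of property (T). The Hodge index theorem still gives a hyperbolic space once one argument of the cubic intersection form is fixed, a fact used by N.-B. Dang and C. Favre \cite{DF21} to study dynamical degrees. This space, however, is not preserved by the group.

We get around this by letting the fixed argument vary. The fourth power of an $L_4$ norm is a sum over quadrilaterals $x,y,x',y'$ in $G$. It is a Gram form in $(y,y')$ when $(x,x')$ is fixed, and also a Gram form in $(x,x')$ when $(y,y')$ is fixed. Such row and column readings of a fourth moment are familiar from the work of A. Harcharras \cite{Har99} on $\Lambda(p)$ sets and of X. Lai \cite{Lai22} on Bochner--Riesz means. In each reading we use the two hyperbolic spaces attached to the two fixed vertices. A first comparison removes the imaginary part of $z$. Each further comparison halves the real part at no cost, and by alternating the two readings we arrive at the norm of the original element.

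The powers of the degree then have to be truncated. For $4/3<p<4$, interpolation gives a holomorphic functional calculus in a sector narrower than a half-plane. The positive integers satisfy the Blaschke condition in such a sector, so we can remove all large degrees. Over a finite field only finitely many elements remain. Over a number field we also apply the $L_4$ estimate to the arithmetic intersection form of the surface, which is again cubic.

Section \ref{s:pre} collects facts on multipliers and on kernels with one positive square. The $L_4$ estimate is proved in an abstract form in Section \ref{s:L4}, and the truncation is carried out in Section \ref{s:trunc}. In Section \ref{s:bir} we apply these results to birational transformations.

\textbf{Notation}. A variety is projective and geometrically integral. A global field is a finite extension of $\Q$ or of $\F_q(T)$. All groups are discrete, $e$ is the identity element, and $\Gamma$ is Euler's Gamma function. Embeddings of von Neumann algebras are unital and normal. For kernels $A,B$ on a set, $A\preceq B$ means that $B-A$ is positive semidefinite on every finite subset. Products and powers of kernels are taken entrywise.

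\section{Preliminaries and some lemmas}\label{s:pre}

\subsection{Noncommutative $L_p$ spaces and Fourier multipliers}
We refer to \cite{PX03} for background. Equip $M_N\otimes\LL G$ with the tensor product of the matrix trace $\tr$ and the canonical trace of $\LL G$, and write $\|\cdot\|_p$ for the associated $L_p$ norm. A \emph{polynomial} is a finite sum $a=\sum_ga_g\otimes\lambda(g)$ with $a_g\in M_N$. For $\varphi:G\to\CC$ we set
\[
T_\varphi a=\sum_g\varphi(g)a_g\otimes\lambda(g),\qquad
\|\varphi\|_{M_p(G)}=\sup\frac{\|T_\varphi a\|_p}{\|a\|_p},
\]
where the supremum is over all $N$ and all nonzero polynomials. By \cite{Pis98}, this is the completely bounded norm of $T_\varphi$ on $L_p(\LL G)$. It is submultiplicative, and it satisfies
\begin{equation}\label{e:basic}
\|\varphi\|_{\ell_\infty}=\|\varphi\|_{M_2(G)}\le\|\varphi\|_{M_p(G)}\le\|\varphi\|_{\ell_1}.
\end{equation}
Put $\varphi^*(g)=\overline{\varphi(g^{-1})}$. Duality and the isometry $a\mapsto a^*$ give
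\begin{equation}\label{e:dual}
\|\overline\varphi\|_{M_{p'}(G)}=\|\varphi\|_{M_p(G)}=\|\varphi^*\|_{M_p(G)},\qquad \tfrac1p+\tfrac1{p'}=1.
\end{equation}

The space $L_p(\LL G)$ has the CBAP if its identity map is the pointwise limit of a net of finite rank maps whose completely bounded norms are uniformly bounded. It has the CCAP if the bound can be taken to be one. Let $\I_p(G)$ denote the closure of the finitely supported functions for the norm $\|\cdot\|_{M_p(G)}$.

\begin{lemma}\label{l:crit}
Let $1<p<\infty$. Suppose that $\varphi_j\in\I_p(G)$, $\|\varphi_j\|_{M_p(G)}\le1$ and $\varphi_j\to1$ pointwise. Then $L_p(\LL G)$ has the CCAP, and the approximating maps can be chosen to be finitely supported multipliers.
\end{lemma}

\begin{proof}
Take a finitely supported $\psi_j$ with $\|\psi_j-\varphi_j\|_{M_p(G)}\le1/j$. The multipliers $(1+1/j)^{-1}\psi_j$ are completely contractive, and they tend to $1$ pointwise by \eqref{e:basic}. They therefore converge to the identity on polynomials, and by density on all of $L_p(\LL G)$.
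\end{proof}

\subsection{Lorentzian kernels}

\begin{definition}
A symmetric kernel $B:Y\times Y\to(0,\infty)$ is \emph{Lorentzian} if its restriction to every finite subset of $Y$ has at most one positive eigenvalue.
\end{definition}

Up to normalization these are the kernels of hyperbolic type of \cite{MP19}. Restriction to two points gives
\begin{equation}\label{e:rcs}
B(y,y')^2\ge B(y,y)B(y',y').
\end{equation}
Parts (i) and (ii) of the next lemma are standard facts about the Klein model of hyperbolic space.

\begin{lemma}\label{l:ker}
Let $B$ be a Lorentzian kernel on $Y$, let $b\in Y$, and put
\[
K(y,y')=\frac{B(b,y)B(b,y')}{B(b,b)B(y,y')}.
\]
\begin{enumerate}[\rm(i)]
\item There are vectors $u_y$ in the open unit ball of a real Hilbert space such that $K(y,y')=(1-\langle u_y,u_{y'}\rangle)^{-1}$.
\item $1\preceq K^r$ for every $r>0$, where $1$ is the constant kernel.
\item For $t>0$, $s\in\R$ and $y_0\in Y$, we have, as kernels in $(y,y')$,
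\[
K(y,y_0)^{is}K(y',y_0)^{-is}\preceq\frac{\Gamma(t)^2}{|\Gamma(t+is)|^2}\,K(y,y')^t.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Extend $B$ to a bilinear form on the real vector space with basis $([y])_{y\in Y}$. Since $B(b,b)>0$, this form is negative semidefinite on the orthogonal complement of $[b]$. The vectors $\xi_y=\frac{B(b,b)}{B(b,y)}[y]-[b]$ lie in this complement, and
\[
-\frac{B(\xi_y,\xi_{y'})}{B(b,b)}=1-\frac1{K(y,y')}.
\]
Hence the right side is a Gram kernel $\langle u_y,u_{y'}\rangle$, and $\|u_y\|<1$ because $K(y,y)>0$. This proves (i).

Write $(z)_m=z(z+1)\cdots(z+m-1)$. By (i), for every $z\in\CC$,
\begin{equation}\label{e:binom}
K(y,y')^z=\sum_{m\ge0}\frac{(z)_m}{m!}\langle u_y^{\otimes m},u_{y'}^{\otimes m}\rangle .
\end{equation}
Taking $z=r$ gives (ii). For (iii), let $(c_y)$ be a finitely supported family of scalars and put $\eta_m=\sum_yc_yu_y^{\otimes m}$. By \eqref{e:binom}, the bound $\|u_{y_0}\|<1$ and the Cauchy--Schwarz inequality,
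\[
\Big|\sum_yc_yK(y,y_0)^{is}\Big|^2
\le\Big(\sum_{m\ge0}\frac{(is)_m(-is)_m}{(t)_m\,m!}\Big)\Big(\sum_{m\ge0}\frac{(t)_m}{m!}\|\eta_m\|^2\Big).
\]
The first factor is ${}_2F_1(is,-is;t;1)=\Gamma(t)^2/|\Gamma(t+is)|^2$ by Gauss's summation formula. The second is $\sum_{y,y'}c_y\overline{c_{y'}}K(y,y')^t$.
\end{proof}

We shall also use the following consequence of the Schur product theorem:
\begin{equation}\label{e:schur}
0\preceq A_1\preceq B_1\ \text{ and }\ 0\preceq A_2\preceq B_2\quad\Longrightarrow\quad 0\preceq A_1A_2\preceq B_1B_2 .
\end{equation}

\section{Complex powers of a degree function}\label{s:L4}

We first isolate the properties of intersection numbers that we need. The terminology follows that of Lorentzian polynomials \cite{BH20}.

\begin{definition}\label{d:deg}
Let $n\in\{2,3\}$. A \emph{Lorentzian form of order $n$} on $G$ is a symmetric function $V:G^n\to(0,\infty)$ that is invariant under simultaneous left translation and satisfies the following condition. If $n=2$, the kernel $V$ is Lorentzian. If $n=3$, the kernel $V(v,\cdot,\cdot)$ is Lorentzian for every $v\in G$. The \emph{degree function} of $V$ is
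\[
\delta(g)=V(e,\dots,e,g)/V(e,\dots,e).
\]
\end{definition}

In this section we normalize $V(e,\dots,e)=1$. Then $\delta\ge1$. For $n=2$ this is \eqref{e:rcs}. For $n=3$ we have $V(x,x,y)=\delta(x^{-1}y)$, so \eqref{e:rcs} gives
\begin{equation}\label{e:inv}
\delta(g^{-1})=V(e,g,g)\le V(e,e,g)^2=\delta(g)^2.
\end{equation}
Applying this twice, we get $\delta(g)\le\delta(g)^4$.

\begin{theorem}\label{t:L4}
Let $\delta$ be the degree function of a Lorentzian form of order $3$ on $G$. Then
\[
\|\delta^{-z}\|_{M_4(G)}\le\frac{\Gamma(\Re z)}{|\Gamma(z)|},\qquad\Re z>0 .
\]
\end{theorem}

Before giving the proof, we set up the sum over quadrilaterals. Fix a polynomial $a$ and put
\[
w(x,x';y,y')=\tr\big(a_{x^{-1}y}\,a_{x'^{-1}y}^*\,a_{x'^{-1}y'}\,a_{x^{-1}y'}^*\big).
\]
For a function $F$ on $G^4$ that is invariant under simultaneous left translation, define
\[
\Lambda(F)=\sum_{G\backslash G^4}F(x,x';y,y')\,w(x,x';y,y').
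\]
This sum has finitely many nonzero terms. It can be computed by setting either $x=e$ or $y=e$. The orbits correspond bijectively to the solutions of $g_1g_2^{-1}g_3g_4^{-1}=e$, where $g_1,\dots,g_4$ are the four subscripts in $w$. Expanding the trace of $(bb^*)^2$ for $b=T_\varphi a$ therefore gives
\begin{equation}\label{e:moment}
\|T_\varphi a\|_4^4=\Lambda\Big(\varphi(x^{-1}y)\,\overline{\varphi(x'^{-1}y)}\,\varphi(x'^{-1}y')\,\overline{\varphi(x^{-1}y')}\Big).
\end{equation}
In particular $\Lambda(1)=\|a\|_4^4$.

\begin{lemma}\label{l:pos}
We have $\Lambda(F)\ge0$ in each of the following cases:
\begin{enumerate}[\rm(i)]
\item for all $x,x'$, the kernel $(y,y')\mapsto F(x,x';y,y')$ is positive semidefinite;
\item for all $y,y'$, the kernel $(x,x')\mapsto F(x,x';y,y')$ is positive semidefinite.
\end{enumerate}
\end{lemma}

\begin{proof}
For fixed $x,x'$ we have $w=\tr(c_yc_{y'}^*)$ with $c_y=a_{x^{-1}y}a_{x'^{-1}y}^*$. In case (i) the kernel $Fw$ is thus positive semidefinite in $(y,y')$, so the sum of its entries is nonnegative. Now set $x=e$ and sum over $x'$.

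For fixed $y,y'$, cyclicity of the trace gives $w=\tr(d_xd_{x'}^*)$ with $d_x=a_{x^{-1}y'}^*a_{x^{-1}y}$. Case (ii) follows in the same way, on setting $y=e$ and summing over $y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:L4}]
Write $z=t+is$ and $C=\Gamma(t)/|\Gamma(z)|$. Consider the following three invariant functions on $G^4$:
\begin{align*}
P&=V(x,x,y)\,V(x',x',y)\,V(x,x,y')\,V(x',x',y'),\\
U&=V(x,x',y)\,V(x,x',y'),\\
W&=V(x,y,y')\,V(x',y,y').
\end{align*}
For fixed $x,x'$, every real power of $P$ or of $U$ has the form $f(y)f(y')$ with $f$ real, and so it is positive semidefinite in $(y,y')$. For $v,b\in G$, let
\[
K_{v,b}(y,y')=\frac{V(v,b,y)\,V(v,b,y')}{V(v,b,b)\,V(v,y,y')}
\]
be the kernel of Lemma \ref{l:ker} associated with $V(v,\cdot,\cdot)$ and $b$.

We first remove the imaginary part of $z$. We claim that
\begin{equation}\label{e:step1}
\|T_{\delta^{-z}}a\|_4^4\le C^4\Lambda(W^{-t}).
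\end{equation}
Fix $x,x'$. Directly from the definitions,
\begin{gather}
K_{x,x}(y,y')\,K_{x',x'}(y,y')=\frac PW,\label{e:id1}\\
\frac{K_{x,x}(y,x')}{K_{x',x'}(y,x)}=\frac{V(x,x,y)}{V(x',x',y)}\cdot\frac{V(x,x,x')}{V(x',x',x)}.\label{e:id2}
\end{gather}
In \eqref{e:id2} the factor $V(x,x',y)$ has cancelled by the symmetry of $V$, and the last quotient does not depend on $y$. Put
\[
h_1(y)=K_{x,x}(y,x')^{-is},\qquad h_2(y)=K_{x',x'}(y,x)^{is}.
\]
By \eqref{e:moment} and \eqref{e:id2}, the left side of \eqref{e:step1} is $\Lambda(F)$ with
\[
F=P^{-t}\cdot h_1(y)\overline{h_1(y')}\cdot h_2(y)\overline{h_2(y')}.
\]
Apply Lemma \ref{l:ker}(iii) to $h_1$ and to $h_2$. Together with \eqref{e:schur} and \eqref{e:id1}, this gives
\[
F\preceq C^4P^{-t}K_{x,x}^tK_{x',x'}^t=C^4W^{-t}
\]
as kernels in $(y,y')$. Hence \eqref{e:step1} follows from Lemma \ref{l:pos}(i).

Next we show that, for every $r>0$,
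\begin{equation}\label{e:step2}
\Lambda(U^{-r})\le\Lambda(W^{-r/2}),\qquad\Lambda(W^{-r})\le\Lambda(U^{-r/2}).
\end{equation}
Fix $x,x'$ again and put $D=V(x,x',x')V(x',x,x)$. Then $D\ge1$, since $\delta\ge1$, and
\[
K_{x,x'}(y,y')\,K_{x',x}(y,y')=\frac{U^2}{DW}.
\]
By Lemma \ref{l:ker}(ii) and \eqref{e:schur}, we have, as kernels in $(y,y')$,
\[
0\preceq U^{-r}\preceq U^{-r}K_{x,x'}^{r/2}K_{x',x}^{r/2}=D^{-r/2}W^{-r/2}\preceq W^{-r/2}.
\]
The last step uses $D\ge1$ and the positivity of $W^{-r/2}$, which the preceding steps establish. Lemma \ref{l:pos}(i) now gives the first inequality in \eqref{e:step2}. Interchanging the pairs $(x,x')$ and $(y,y')$ interchanges $U$ and $W$. Thus $W^{-r}\preceq U^{-r/2}$ as kernels in $(x,x')$ for fixed $y,y'$, and Lemma \ref{l:pos}(ii) gives the second inequality.

Iterating \eqref{e:step2}, we obtain $\Lambda(W^{-t})\le\Lambda(W^{-t/4^j})$ for all $j\ge1$. Since $\Lambda$ is a finite sum, the right side tends to $\Lambda(1)=\|a\|_4^4$ as $j\to\infty$. Combined with \eqref{e:step1}, this proves the theorem.
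\end{proof}

For forms of order $2$ the same bound holds on $L_\infty$. Estimates of this kind for Lorentz groups go back to J. De Canni\`ere and U. Haagerup \cite{DH85}. We include the short proof.

\begin{lemma}\label{l:Linf}
Let $\delta$ be the degree function of a Lorentzian form of order $2$ on $G$. Then $\|\delta^{-z}\|_{M_\infty(G)}\le\Gamma(\Re z)/|\Gamma(z)|$ for $\Re z>0$.
\end{lemma}

\begin{proof}
Let $t$ and $C$ be as above. Apply Lemma \ref{l:ker}(i) to $V$ with $b=e$. Then $1-\|u_x\|^2=\delta(x)^{-2}$, and \eqref{e:binom} gives
\[
\delta(x^{-1}y)^{-z}=\delta(x)^{-z}\delta(y)^{-z}\sum_{m\ge0}\frac{(z)_m}{m!}\langle u_x^{\otimes m},u_y^{\otimes m}\rangle .
\]
The quotients $|(z)_m|/(t)_m$ are nondecreasing in $m$, and they tend to $C$ by Euler's limit formula. Splitting each coefficient evenly, we can therefore write $\delta(x^{-1}y)^{-z}=\langle\alpha_x,\beta_y\rangle$ with
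\[
\|\alpha_x\|^2=\|\beta_x\|^2=\delta(x)^{-2t}\sum_{m\ge0}\frac{|(z)_m|}{m!}\|u_x\|^{2m}\le C\delta(x)^{-2t}(1-\|u_x\|^2)^{-t}=C.
\]
Such a factorization implies $\|\delta^{-z}\|_{M_\infty(G)}\le C$, see \cite{BF84}.
\end{proof}

Since $\delta\ge1$, we also have $\|\delta^{-z}\|_{M_2(G)}\le1$. Interpolation and \eqref{e:dual} now give the following statement.

\begin{corollary}\label{c:interp}
Let $\delta$ be the degree function of a Lorentzian form of order $n\in\{2,3\}$ on $G$. Let $1<p<\infty$ and suppose that $\theta=2(n-1)|\frac12-\frac1p|\le1$. Then
\begin{equation}\label{e:interp}
\|\delta^{-z}\|_{M_p(G)}\le\Big(\frac{\Gamma(\Re z)}{|\Gamma(z)|}\Big)^{\theta},\qquad\Re z>0.
\end{equation}
\end{corollary}

\section{Truncation of the multipliers}\label{s:trunc}

In this section $\delta$, $p$ and $\theta$ are as in Corollary \ref{c:interp}, and we assume that $\theta<1$. This means $1<p<\infty$ if $n=2$, and $4/3<p<4$ if $n=3$. Fix $\kappa>1$ with $\kappa\theta<1$, and fix $0<t<1$. We pass from complex powers to other functions of $\delta$ by the Mellin transform, as in \cite{Cow83}.

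\begin{lemma}\label{l:mellin}
Let $\eps>0$, and let $\Phi$ be a holomorphic function on $\{\Re\zeta>0\}$ such that $|1-\Phi(\zeta)|\le2\min\{1,\eps|\zeta|\}$. Then
\[
\|\delta^{-2t}-\delta^{-2t}\Phi(\delta^\kappa)\|_{M_p(G)}\le C_{t,\kappa,\theta}\,\eps^{t/\kappa}.
\]
\end{lemma}

\begin{proof}
The function $h(u)=e^{-tu}(1-\Phi(e^{\kappa u}))$ is holomorphic in the strip $|\Im u|<\pi/(2\kappa)$. Since $0<t<\kappa$, it decays exponentially as $|\Re u|\to\infty$, uniformly in the strip. For $|v|<\pi/(2\kappa)$,
\[
\int_\R|h(u+iv)|\,du\le2\int_\R e^{-tu}\min\{1,\eps e^{\kappa u}\}\,du=\Big(\frac2t+\frac2{\kappa-t}\Big)\eps^{t/\kappa}.
\]
Choose $\gamma$ with $\theta\pi/2<\gamma<\pi/(2\kappa)$, and put $\widehat h(s)=\int_\R h(u)e^{isu}du$. Moving the line of integration to $\Im u=\gamma\operatorname{sgn}s$, we get
\[
|\widehat h(s)|\le C_{t,\kappa}\,\eps^{t/\kappa}e^{-\gamma|s|}.
\]
Fourier inversion gives, pointwise on $G$,
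\[
\delta^{-2t}-\delta^{-2t}\Phi(\delta^\kappa)=\delta^{-t}h(\log\delta)=\frac1{2\pi}\int_\R\widehat h(s)\,\delta^{-t-is}\,ds .
\]
By \eqref{e:interp} and Stirling's formula,
\[
\|\delta^{-t-is}\|_{M_p(G)}\le C_t(1+|s|)^{1/2}e^{\theta\pi|s|/2}.
\]
Since $\gamma>\theta\pi/2$, the lemma follows from Minkowski's inequality.
\end{proof}

\begin{corollary}\label{c:trunc}
The following statements hold for the norm $\|\cdot\|_{M_p(G)}$.
\begin{enumerate}[\rm(i)]
\item $\delta^{-2t}\exp(-\eps\delta^\kappa)$ converges to $\delta^{-2t}$ as $\eps\to0$.
\item Suppose that $\nu\delta$ is integer-valued for some $\nu>0$. Then $\delta^{-2t}$ is a limit of functions each of which is supported in a set of the form $\{\delta\le R\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take $\Phi(\zeta)=e^{-\eps\zeta}$ in Lemma \ref{l:mellin}. For (ii), put $r_m=(m/\nu)^\kappa$ and
\[
\Phi_N(\zeta)=\prod_{m>N}\frac{r_m-\zeta}{r_m+\zeta},\qquad\eps_N=\sum_{m>N}\frac1{r_m}.
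\]
Since $\kappa>1$, we have $\eps_N\to0$. For $\Re\zeta>0$, the $m$th factor has modulus at most one and differs from $1$ by at most $2|\zeta|/r_m$. Hence the product converges locally uniformly and $|1-\Phi_N(\zeta)|\le2\min\{1,\eps_N|\zeta|\}$. Moreover $\Phi_N(\delta(g)^\kappa)=0$ whenever $\nu\delta(g)>N$. Now apply Lemma \ref{l:mellin}.
\end{proof}

\section{Groups of birational transformations}\label{s:bir}

\subsection{The geometric intersection form}
Let $X$ be a variety of dimension $n\in\{2,3\}$ over a field $k$. Embed $X$ in $\PP^N$ by a very ample line bundle $H$. Given finitely many $g_i\in\Bir(X)$, there are a variety $Y$ and a birational morphism $\pi:Y\to X$ such that all the maps $f_i=g_i^{-1}\circ\pi$ are morphisms. For example, one can take the closure of the joint graph of the $g_i^{-1}$. We define
\[
V(g_1,\dots,g_n)=(f_1^*H\cdots f_n^*H)\in\Z .
\]
Any two choices of $Y$ are dominated by a third, so by the projection formula $V$ does not depend on the choice.

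\begin{lemma}\label{l:geo}
$V$ is a Lorentzian form of order $n$ on $\Bir(X)$. Its degree function is $\delta(g)=\deg(g^{-1})$.
\end{lemma}

\begin{proof}
Symmetry and the formula for $\delta$ are clear. Given $g\in\Bir(X)$, choose $Y$ so that $g\circ\pi$ is also a morphism. Replacing $\pi$ by $g\circ\pi$ and $g_i$ by $gg_i$ leaves the $f_i$ unchanged, which proves invariance.

For the remaining properties we may assume that $k$ is algebraically closed. Take $g_0,\dots,g_m\in\Bir(X)$, a common $Y$, and $L_i=f_i^*H$. If $n=2$, let $S$ be a resolution of singularities of $Y$, so that $V(g_i,g_j)=(L_i\cdot L_j)_S$.

If $n=3$, the inverse image under $f_0$ of a general hyperplane section is irreducible by Bertini's theorem \cite[Th\'eor\`eme 6.10]{Jou83}. It also meets the open set on which all the $f_i$ are isomorphisms. Let $\mu\ge1$ be its multiplicity, and let $S$ be a resolution of the underlying reduced surface. Then $V(g_0,g_i,g_j)=\mu\,(L_i\cdot L_j)_S$.

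In both cases each $f_i$ maps $S$ birationally onto its image, so the pullback of $L_i$ to $S$ is nef and has positive self-intersection. By the Hodge index theorem on $S$, the matrix $\big((L_i\cdot L_j)_S\big)_{i,j}$ has at most one positive eigenvalue. Its entries are nonnegative and satisfy $(L_i\cdot L_j)_S^2\ge(L_i^2)_S(L_j^2)_S>0$, so they are positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:deg}]
By Lemma \ref{l:geo} we have $\deg^{-z}=(\delta^{-\bar z})^*$. The result follows from Theorem \ref{t:L4} and \eqref{e:dual}.
\end{proof}

To count birational maps we use Chow forms. Let $Z_g\subset X\times X$ be the closure of the graph of $g^{-1}$, embedded in projective space by the Segre map. Its degree is
\[
\sum_{j=0}^n\binom njV(\underbrace{e,\dots,e}_{n-j},\underbrace{g,\dots,g}_{j}).
\]
This is bounded in terms of $\delta(g)$, by \eqref{e:inv} when $n=3$. The map $g$ is determined by $Z_g$, hence by the Chow form of $Z_g$. For each $R$ we thus obtain an injection
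\begin{equation}\label{e:chow}
\{g\in\Bir(X):\delta(g)\le R\}\longrightarrow\PP^{m_1}(k)\sqcup\dots\sqcup\PP^{m_l}(k),
\end{equation}
where $l$ and the $m_i$ depend only on $X$, $H$ and $R$.

\begin{proof}[Proof of Theorem \ref{t:main}{\rm(i)} and {\rm(ii)} in positive characteristic]
First let $k$ be finite, and restrict $V$ to $G$. The assumption on $p$ says that $\theta<1$. The function $(H^n)\,\delta$ is integer-valued, and the sets $\{\delta\le R\}$ are finite by \eqref{e:chow}. Hence Corollary \ref{c:trunc}(ii) shows that $\delta^{-2t}\in\I_p(G)$ for $0<t<1$. These functions have norm at most one by \eqref{e:interp}, and they tend to $1$ pointwise as $t\to0$. Lemma \ref{l:crit} gives the conclusion.

Now let $X$ be a surface over a global field $k$ of positive characteristic, with field of constants $\F_q$. Then $k(X)$ is a finitely generated regular extension of $\F_q$ of transcendence degree three. It is therefore the function field of a threefold $X'$ over $\F_q$, and $\Bir(X)$ is a subgroup of $\Bir(X')$. So the first case applies.
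\end{proof}

\subsection{The arithmetic intersection form}
Let $X\subset\PP^N$ be a surface over a number field $k$. We use the intersection theory of adelic line bundles \cite{Zha95,YZ17}. On a surface over $k$ this is a symmetric trilinear pairing of integrable adelic line bundles. It is invariant under pullback by birational morphisms and nonnegative on nef bundles, and pullbacks of nef bundles are nef. We need the following case of the arithmetic Hodge index theorem of X. Yuan and S.-W. Zhang.

\begin{lemma}[see \cite{YZ17}]\label{l:YZ}
Let $Y$ be a smooth surface over $k$. Let $\overline L$ be a nef adelic line bundle on $Y$ whose underlying bundle $L$ is big, and let $\overline M$ be an integrable adelic line bundle with $(M\cdot L)=0$. Then $(\overline M^2\cdot\overline L)\le0$.
\end{lemma}

Let $\overline H_0$ be the restriction to $X$ of $\mathcal O(1)$, with its standard integral model and the Fubini--Study metrics. Let $\overline E$ be the trivial bundle in which the section $1$ has norm $1/2$ at the Archimedean places and norm one at the others. Both are nef. There is a constant $c>0$ such that $(\overline E\cdot\overline L\cdot\overline L')=c\,(L\cdot L')$ for all $\overline L,\overline L'$. Put $\overline H=\overline H_0+\overline E$. With $f_i:Y\to X$ as before, and $Y$ chosen smooth, we define
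\[
\widehat V(g_1,g_2,g_3)=(f_1^*\overline H\cdot f_2^*\overline H\cdot f_3^*\overline H).
\]

\begin{lemma}\label{l:arith}
$\widehat V$ is a Lorentzian form of order $3$ on $\Bir(X)$. Let $\rho$ be its degree function. For every $R$ there is a constant $C_R$ such that
\begin{equation}\label{e:count}
\#\{g\in\Bir(X):\delta(g)\le R,\ \rho(g)+\rho(g^{-1})\le A\}\le\exp(C_RA),\qquad A\ge1.
\end{equation}
\end{lemma}

\begin{proof}
Symmetry, invariance and independence of $Y$ are proved as for $V$. Expanding $\overline H=\overline H_0+\overline E$ produces only nonnegative terms, one of which is $cV(g_2,g_3)>0$. Hence $\widehat V>0$.

Take $g_0,g_1,\dots,g_m\in\Bir(X)$. Let $\alpha_1,\dots,\alpha_m$ be integers satisfying
\[
\sum_i\alpha_iV(g_0,g_i)=0.
\]
Lemma \ref{l:YZ}, applied to $\overline L=f_0^*\overline H$ and $\overline M=\sum_i\alpha_if_i^*\overline H$, gives
\[
\sum_{i,j}\alpha_i\alpha_j\widehat V(g_0,g_i,g_j)\le0.
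\]
The linear condition has integer coefficients, so this inequality extends to all its real solutions by homogeneity and density. A real quadratic form that is nonpositive on a hyperplane has at most one positive eigenvalue. Thus $\widehat V$ is Lorentzian.

The Segre map pulls the Fubini--Study metric back to the product of the Fubini--Study metrics. The height of $Z_g$ is therefore
\[
\big((\pi^*\overline H_0+(g^{-1}\circ\pi)^*\overline H_0)^3\big)\le\widehat V(e,e,e)\big(2+3\rho(g)+3\rho(g^{-1})\big).
\]
With compatible normalizations, the height of a subvariety of a fixed projective space differs from the logarithmic Weil height of its Chow form by at most a constant times its degree \cite[Section 4.3]{BGS94}. Hence \eqref{e:chow} maps the set in \eqref{e:count} to points of logarithmic height at most $C'_RA$. In a fixed projective space over $k$, the number of such points grows at most exponentially in $A$.
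\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}{\rm(i)} for number fields]
Let $4/3<p<4$, and choose $\kappa>1$ with $4\kappa|\frac12-\frac1p|<1$. Then Section \ref{s:trunc} applies with this $\kappa$ to the restrictions of both $\delta$ and $\rho$ to $G$. For $0<t<1$ put
\[
\varphi_t(g)=\delta(g)^{-2t}\rho(g)^{-2t}\rho(g^{-1})^{-2t}.
\]
By \eqref{e:interp} and \eqref{e:dual} we have $\|\varphi_t\|_{M_p(G)}\le1$. Also $\varphi_t\to1$ pointwise as $t\to0$.

Apply Corollary \ref{c:trunc}(ii) to the first factor of $\varphi_t$, and Corollary \ref{c:trunc}(i) together with \eqref{e:dual} to the other two. This shows that $\varphi_t$ is a limit, in the norm $\|\cdot\|_{M_p(G)}$, of functions
\[
\psi(g)\,\rho(g)^{-2t}\rho(g^{-1})^{-2t}\exp\big(-\eps\rho(g)^\kappa-\eps\rho(g^{-1})^\kappa\big),
\]
where $\eps>0$ and $\psi$ is bounded and supported in some set $\{\delta\le R\}$. Since $\kappa>1$, each of these functions lies in $\ell_1(G)$ by \eqref{e:count}, and hence in $\I_p(G)$ by \eqref{e:basic}. Therefore $\varphi_t\in\I_p(G)$, and Lemma \ref{l:crit} completes the proof.
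\end{proof}

\subsection{Optimality and non-embedding}
We rely on the following result of Lafforgue and de la Salle and of de Laat and de la Salle.

\begin{lemma}[see \cite{LdlS11,dLdlS18}]\label{l:fail}
Let $d\in\{2,3\}$, and let $G$ be $\SL_{2d-1}(\Z)$ or a lattice in $\SL_{2d-1}(\F_q((T^{-1})))$. If $1<p<\infty$ and $|\frac12-\frac1p|>\frac1{2d}$, then $L_p(\LL G)$ fails the CBAP.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{t:main}{\rm(iii)} and Corollary \ref{c:main}]
Suppose that $\LL G'$ embeds in $\LL G$. The trace-preserving conditional expectation onto the image is completely contractive on $L_p$. Moreover $L_p(\LL G')$ does not depend, up to complete isometry, on the choice of a faithful normal trace. Hence the CBAP passes from $L_p(\LL G)$ to $L_p(\LL G')$. This applies in particular when $G'$ is a subgroup of $G$.

Let $m\in\{3,5\}$ and $n\ge m$. For any field $k$, the group $\Cr_n(k)$ contains $\SL_m(\Z)$, acting by monomial transformations. For a global field $K$, the group $\Cr_{n-1}(K)$ contains $\PGL_m(K)$. In characteristic zero, $\PGL_m(K)$ contains $\SL_m(\Z)$ because $m$ is odd. In positive characteristic it contains the kernel of the reduction map $\SL_m(\F_q[T])\to\SL_m(\F_q)$, which is a lattice in $\SL_m(\F_q((T^{-1})))$.

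By Lemma \ref{l:fail}, the $L_p$ spaces of $\Cr_n(k)$ and $\Cr_{n-1}(K)$ therefore fail the CBAP for $p\notin[4/3,4]$ when $n\ge3$, and for $p\notin[3/2,3]$ when $n\ge5$. The case $n=3$ is Theorem \ref{t:main}(iii). Comparing with Theorem \ref{t:main}(ii) at $p=5$ gives Corollary \ref{c:main}(i), and comparing with Theorem \ref{t:main}(i) at $p=7/2$ gives Corollary \ref{c:main}(ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGS94} J.-B. Bost, H. Gillet and C. Soul\'e, \emph{Heights of projective varieties and positive Green forms}, J. Amer. Math. Soc. \textbf{7} (1994), 903--1027.

\bibitem{BF84} M. Bo\.zejko and G. Fendler, \emph{Herz--Schur multipliers and completely bounded multipliers of the Fourier algebra of a locally compact group}, Boll. Un. Mat. Ital. A (6) \textbf{3} (1984), 297--302.

\bibitem{BH20} P. Br\"and\'en and J. Huh, \emph{Lorentzian polynomials}, Ann. of Math. (2) \textbf{192} (2020), 821--891.

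\bibitem{Can11} S. Cantat, \emph{Sur les groupes de transformations birationnelles des surfaces}, Ann. of Math. (2) \textbf{174} (2011), 299--340.

\bibitem{CK23} P.-E. Caprace and M. Kassabov, \emph{Tame automorphism groups with property (T) and alternating quotients}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem{Cow83} M. Cowling, \emph{Harmonic analysis on semigroups}, Ann. of Math. (2) \textbf{117} (1983), 267--283.

\bibitem{DF21} N.-B. Dang and C. Favre, \emph{Spectral interpretations of dynamical degrees and applications}, Ann. of Math. (2) \textbf{194} (2021), 299--359.

\bibitem{DH85} J. De Canni\`ere and U. Haagerup, \emph{Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups}, Amer. J. Math. \textbf{107} (1985), 455--500.

\bibitem{Har99} A. Harcharras, \emph{Fourier analysis, Schur multipliers on $S^p$ and non-commutative $\Lambda(p)$-sets}, Studia Math. \textbf{137} (1999), 203--260.

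\bibitem{Jou83} J.-P. Jouanolou, \emph{Th\'eor\`emes de Bertini et applications}, Progr. Math., vol. 42, Birkh\"auser, 1983.

\bibitem{JR03} M. Junge and Z.-J. Ruan, \emph{Approximation properties for noncommutative $L_p$-spaces associated with discrete groups}, Duke Math. J. \textbf{117} (2003), 313--341.

\bibitem{dLdlS18} T. de Laat and M. de la Salle, \emph{Approximation properties for noncommutative $L^p$-spaces of high rank lattices and nonembeddability of expanders}, J. Reine Angew. Math. \textbf{737} (2018), 49--69.

\bibitem{LdlS11} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011), 71--116.

\bibitem{Lai22} X. Lai, \emph{Sharp estimates of noncommutative Bochner--Riesz means on two-dimensional quantum tori}, Comm. Math. Phys. \textbf{390} (2022), 193--230.

\bibitem{LL26} X. Lai and S. Liu, \emph{Completely contractive approximation on noncommutative $L^p$-spaces of $\mathrm{SL}_3$ lattices}, arXiv:2612.13184.

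\bibitem{MP19} N. Monod and P. Py, \emph{Self-representations of the M\"obius group}, Ann. H. Lebesgue \textbf{2} (2019), 259--280.

\bibitem{Pis98} G. Pisier, \emph{Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps}, Ast\'erisque \textbf{247} (1998).

\bibitem{PX03} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, Handbook of the geometry of Banach spaces, vol. 2, North-Holland, 2003, pp. 1459--1517.

\bibitem{dlS26} M. de la Salle, \emph{Kakeya conjecture and high-rank lattice von Neumann algebras}, arXiv:2602.14623.

\bibitem{YZ17} X. Yuan and S.-W. Zhang, \emph{The arithmetic Hodge index theorem for adelic line bundles}, Math. Ann. \textbf{367} (2017), 1123--1171.

\bibitem{Zha95} S.-W. Zhang, \emph{Small points and adelic metrics}, J. Algebraic Geom. \textbf{4} (1995), 281--300.

\end{thebibliography}

\end{document}
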